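\documentclass[11pt,leqno]{amsart}
\usepackage{amssymb,amsmath}
\theoremstyle{plain}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{fact}[prop]{Fact}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newtheorem*{corD}{Corollary D}
\newtheorem*{thmE}{Theorem E}
\newtheorem*{quesF}{Question F}
\theoremstyle{remark}
\newtheorem{rem}[prop]{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\caO}{\mathcal{O}}
\newcommand{\caH}{\mathcal{H}}
\newcommand{\caL}{\mathcal{L}}
\newcommand{\uH}{\underline{\mathcal{H}}}
\newcommand{\Gnc}{G_{\mathrm{nc}}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\con}{\mathrm{con}}
\newcommand{\idn}{\mathrm{ind}}
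\newcommand{\FP}{\mathrm{FP}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\eps}{\varepsilon}

\title[The Bass conjecture for t.d.l.c.~groups]{The Bass conjecture and Selberg's principle for totally disconnected locally compact groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be any totally disconnected locally compact group. The Hattori--Stallings rank of a finitely generated projective discrete $\C[G]$-module is a smooth measure on $G$, defined up to conjugation. We prove that every invariant Radon measure on the non-compact elements of $G$ annihilates this rank (cf.~Theorem~A). For discrete groups this is the Bass conjecture, and for reductive $p$-adic groups it is the abstract Selberg principle.

If $G$ is $p$-adic analytic, the rank even has a representative supported on compact elements. For arbitrary $G$ it has a representative supported on elements which normalise a compact open subgroup. The main tool is a vanishing theorem for cocycles of high degree which holds uniformly on all graphs of bounded degree.
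\end{abstract}

\maketitle

\section{Introduction}
\label{s:intro}

Let $G$ be a totally disconnected locally compact (= t.d.l.c.) group, and let $\caH(G)$ be its convolution algebra of compactly supported measures with locally constant density. A finitely generated projective discrete $\C[G]$-module $P$ has a \emph{Hattori--Stallings rank}
\[
r(P)\in\uH(G),
\]
where $\uH(G)$ is the space of coinvariants of $\caH(G)$ under conjugation (cf.~\S\ref{ss:rank}). For unimodular $G$ and rational $P$, I.~Castellano, G.~Chinello and Th.~Weigel \cite{ccw} studied the value $\tilde\rho(P)$ of this class at the identity. They proved an analogue of Kaplansky's positivity theorem and used $\tilde\rho$ to define the Euler--Poincar\'e characteristic $\tilde\chi_G$. The present paper is concerned with the rank at the other elements of $G$.

An element is called \emph{compact} if it lies in a compact subgroup. The set $\Gnc$ of non-compact elements is open and closed, so $r(P)$ has a restriction $r(P)|_{\Gnc}$. A module induced from a compact open subgroup has a rank supported in that subgroup, and two classical statements say that no projective module behaves differently. For discrete groups, H.~Bass \cite{bass} conjectured that $r(P)$ vanishes on elements of infinite order. For reductive $p$-adic groups, the \emph{abstract Selberg principle} of P.~Blanc and J.-L.~Brylinski \cite{bb} asserts that the orbital integrals of $r(P)$ vanish at non-compact elements. Our main result shows that this is a property of all t.d.l.c.~groups.

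We call a linear form $\nu$ on $\uH(G)$ a \emph{Radon trace} if $f\mapsto\nu([f\mu])$ is given by a Radon measure on $G$, where $\mu$ is a left Haar measure. For unimodular $G$ the Radon traces are the conjugation invariant Radon measures.

\begin{thmA}
Let $G$ be a t.d.l.c.~group, and let $P$ be a finitely generated projective discrete $\C[G]$-module. Then there is a compact set $C\subseteq\Gnc$ such that, for every $\eps>0$, the class $r(P)|_{\Gnc}$ has a representative $f\mu$ with $\mathrm{supp}(f)\subseteq C$ and $\|f\|_\infty\leq\eps$.

Consequently, $\nu(r(P))=0$ for every Radon trace $\nu$ concentrated on $\Gnc$. In particular, every orbital integral at a non-compact element which defines a Radon trace vanishes on $r(P)$.
\end{thmA}

\begin{rem}
The Bass conjecture was verified for many classes of discrete groups (see, e.g., \cite{bass,eck,bcm}) before a proof for all of them was announced in September 2026 \cite{oai}. We have seen only the abstract of \cite{oai} and use nothing from it. Our argument reproves its result on complex group rings. We claim no priority for the discrete case, nor for any part of the method which the two proofs may share.

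For non-discrete groups, the results known to us rely on the structure of reductive groups or on an action on a tree or a building (cf.~\cite{jv,bb,hn,sch}, and \cite{bl} for a stronger $K$-theoretic statement in the reductive case). A general t.d.l.c.~group has no such geometry. It need not have a lattice either, its conjugacy classes are not isolated, and its centralisers may fail to be unimodular.
\end{rem}

If $G$ is not discrete, $\uH(G)$ may carry linear forms which are not Radon traces. So one may ask for the stronger, purely algebraic identity $r(P)|_{\Gnc}=0$. We prove it for a class containing both the discrete groups and the reductive groups over finite extensions of $\Q_p$. A profinite group has \emph{finite rank} if, for some $d$, all of its closed subgroups are topologically generated by $d$ elements. Every $p$-adic analytic group has a compact open subgroup of finite rank (cf.~\cite[Chap.~8]{ddms}).

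\begin{thmB}
Let $G$ be a t.d.l.c.~group with a compact open subgroup of finite rank, e.g., a $p$-adic analytic group. Then $r(P)|_{\Gnc}=0$ in $\uH(G)$ for every finitely generated projective discrete $\C[G]$-module $P$.
\end{thmB}

For arbitrary $G$, G.~Willis' scale function gives the algebraic identity on a large part of $\Gnc$. An element is called \emph{uniscalar} if it normalises a compact open subgroup.

\begin{thmC}
For every t.d.l.c.~group $G$ and every finitely generated projective discrete $\C[G]$-module $P$, the class $r(P)$ has a representative supported on uniscalar elements.
\end{thmC}

Suppose that $G$ is unimodular and of type $\FP$ (cf.~\cite{cw}). The alternating sum of the ranks in a finite projective resolution of the trivial module is a class $r_G\in\uH(G)$ whose value at the identity gives $\tilde\chi_G$. By Theorem~A, $r_G$ has the vanishing property of the Euler--Poincar\'e functions of R.~Kottwitz \cite{kot}, whether or not $G$ has a cocompact topological model. Theorems~B and~C have the following consequence. Recall that a discrete module $V$ is \emph{admissible} if $\dim V^{\caO}<\infty$ for all compact open subgroups $\caO$.

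\begin{corD}
Assume that $G$ has a compact open subgroup of finite rank, or that all uniscalar elements of $G$ are compact. Let $P$ be a finitely generated projective discrete $\C[G]$-module.
\begin{itemize}
\item[(a)] $r(P)$ is a $\C$-linear combination of ranks of modules induced from finite-dimensional discrete modules of compact open subgroups.
\item[(b)] For admissible $V$, the dimension of $\Hom_G(P,V)$ depends only on the restrictions of $V$ to the compact open subgroups. If $G$ is of type $\FP$, the same holds for $\sum_i(-1)^i\dim\dd\mathrm{H}^i(G,V)$.
\end{itemize}
\end{corD}

The proofs of Theorems~A and~B rest on a statement about graphs. A \emph{$k$-cochain} on a graph with vertex set $V$ is a function $V^{k+1}\to\C$, and $\delta$ is the usual coboundary operator. A \emph{$k$-walk} is a tuple $(x_0,\dots,x_k)$ in which consecutive vertices are equal or adjacent. Balls are denoted by $B(x,R)$.

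\begin{thmE}
For every $D\geq1$ there is $k_0$ with the following property. Let $k\geq k_0$ and $\eps\geq0$. One can assign to every connected graph $\Gamma$ of degree at most $D$ an operator $h_\Gamma$ from $k$-cochains to alternating $(k-1)$-cochains,
\[
(h_\Gamma c)(\tau)=\textstyle\sum_\sigma a_\Gamma(\tau,\sigma)\,c(\sigma),
\]
such that the following hold. Here $x_0$ is the first vertex of $\tau$, resp.~of the walk.
\begin{itemize}
\item[(a)] The coefficients $a_\Gamma(\tau,\sigma)$ are invariant under isomorphisms of graphs, and they vanish unless $\tau$ and $\sigma$ lie in $B(x_0,3k+1)$.
\item[(b)] For every alternating $k$-cocycle $c$ and every $k$-walk $\sigma$, the number $|(c-\delta h_\Gamma c)(\sigma)|$ is at most $\eps$ times the maximum of $|c|$ on $B(x_0,3k+1)^{k+1}$.
\item[(c)] If $\eps>0$, there is $R=R(D,k,\eps)$ such that $a_\Gamma(\tau,\sigma)$ depends only on the graph $B(x_0,R)$ marked with $\tau$ and $\sigma$.
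\end{itemize}
\end{thmE}

In Section~\ref{s:rank} we write $r(P)|_{\Gnc}$, in every even degree, as the value of a cocycle on a cycle made of walks. The cocycle lives on the graphs $\langle g\rangle\backslash G/\caO$, $g\in\Gnc$. This is an explicit form of the periodicity argument from cyclic homology (cf.~\cite{burg,eck,bb}). Section~\ref{s:dyn} supplies the required continuity in $g$ and proves Theorem~C. Theorem~E is proved in Section~\ref{s:graph}. The idea that small volume forces a drop in dimension goes back to M.~Gromov \cite{gro} (see also \cite{guth,pap}). We implement it with the random Voronoi decompositions of \cite{mpx} and the resampling algorithm of \cite{mt}, which need neither a free action nor an invariant measure. Section~\ref{s:proofs} completes the proofs.

The following question is not settled here. By Theorem~C it concerns only the non-compact uniscalar elements.

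\begin{quesF}
Does the algebraic identity $r(P)|_{\Gnc}=0$ hold for every t.d.l.c.~group?
\end{quesF}

\section{The Hattori--Stallings rank and cochains}
\label{s:rank}

Throughout, $G$ is a t.d.l.c.~group, not necessarily unimodular. For a compact open subgroup $U$, let $\mu_U$ be the left Haar measure with $\mu_U(U)=1$. Conjugation by $h\in G$ carries $\mu_U$ to $\mu_{hUh^{-1}}$.

\subsection{The rank}
\label{ss:rank}
We write $[\phi]$ for the class of $\phi\in\caH(G)$ in $\uH(G)$. If $\Omega\subseteq G$ is open, closed and invariant under conjugation, restriction of measures to $\Omega$ induces a projection $r\mapsto r|_\Omega$ of $\uH(G)$.

Let $P$ be a finitely generated projective discrete $\C[G]$-module. For some compact open subgroup $\caO$ it is a direct summand of $\C[Y]^n$, where $Y=G/\caO$. Let $o\in Y$ be the trivial coset. The projection onto $P$ is given by a $G$-invariant kernel $e\colon Y\times Y\to M_n(\C)$ which is supported on finitely many $G$-orbits and satisfies
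\begin{equation}
\label{eq:idem}
\textstyle\sum_{y\in Y}e(x,y)\,e(y,z)=e(x,z).
\end{equation}
Identify $g\caO\in Y$ with the restriction of $\mu_\caO$ to $g\caO$. Then the projection becomes right convolution with an idempotent matrix over $\caH(G)$, and the rank is the class of its trace:
\begin{equation}
\label{eq:rank}
r(P)=\big[\,\tr\, e(o,go)\cdot\mu_\caO(\dd g)\,\big].
\end{equation}
As usual, $\uH(G)=\caH(G)/[\caH(G),\caH(G)]$, and \eqref{eq:rank} depends only on $P$. In the situation of \cite[\S4.3]{ccw} one has $\tilde\rho(P)=\tr\,e(o,o)\cdot\mu_\caO$.

Join distinct $x,y\in Y$ by an edge if $e(x,y)\neq0$ or $e(y,x)\neq0$. This makes $Y$ a $G$-graph of finite degree. We fix an upper bound $D\geq1$ for the degree.

\subsection{Mass transport}
Let $Z$ be a $G$-set with compact open stabilisers. Call $F\colon G\times Z\to\C$ a \emph{test function} if
\begin{itemize}
\item[(i)] $F(hgh^{-1},hz)=F(g,z)$ for all $g,h\in G$ and $z\in Z$;
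\item[(ii)] each $F(\cdot,z)$ is locally constant with compact support;
\item[(iii)] $F(\cdot,z)=0$ for $z$ outside finitely many orbits.
\end{itemize}
The class $[F(\cdot,z)\mu_{G_z}]$ then depends only on the orbit of $z$, and we put
\[
I(F)=\sum_{z\in G\backslash Z}\big[F(\cdot,z)\,\mu_{G_z}\big]\in\uH(G).
\]

\begin{lem}
\label{lem:mtp}
Let $\pi\colon Z\to Z'$ be a map of $G$-sets with compact open stabilisers, and let $F$ be a test function on $G\times Z$. Then $(\pi_*F)(g,z')=\sum_{\pi(z)=z'}F(g,z)$ is a test function and $I(\pi_*F)=I(F)$.
\end{lem}

\begin{proof}
We may assume that $Z=G/U$ and $Z'=G/U'$ with $U\subseteq U'$. Then
\[
(\pi_*F)(\cdot,U')\,\mu_{U'}=\frac1{|U':U|}\sum_{h\in U'/U}F(\cdot,hU)\,\mu_U .
\]
Conjugation by $h\in U'$ preserves $\mu_U$, so each summand is conjugate to $F(\cdot,U)\mu_U$.
\end{proof}

\subsection{Pairing with cochains}
Let $\Omega\subseteq G$ be open, closed and invariant under conjugation. A \emph{$k$-cochain on $\Omega$} is a function $c(g;x_0,\dots,x_k)$ on $\Omega\times Y^{k+1}$ which is locally constant in $g$ and satisfies
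\[
c(hgh^{-1};hx_0,\dots,hx_k)=c(g;x_0,\dots,x_k)\qquad(h\in G).
\]
We extend it by zero outside $\Omega$. It is called \emph{periodic} if its value does not change when any single $x_i$ is replaced by $gx_i$. Let $d_i$ denote the deletion of $x_i$, so that $\delta c=\sum_i(-1)^ic\circ d_i$. Put
\[
z_k(g;x_0,\dots,x_k)=\tr\big(e(x_0,x_1)\cdots e(x_{k-1},x_k)\,e(x_k,gx_0)\big).
\]
This vanishes unless $(x_0,\dots,x_k,gx_0)$ is a walk. Hence $z_kc$ is a test function, and we may define
\[
\langle c\rangle=I(z_k\,c)\in\uH(G).
\]
For the constant $0$-cochain one has $\langle1\rangle=r(P)|_\Omega$. By Lemma~\ref{lem:mtp},
\begin{equation}
\label{eq:rep}
\langle c\rangle=[f\mu_\caO],\qquad f(g)=\sum_{x_1,\dots,x_k}(z_k\,c)(g;o,x_1,\dots,x_k).
\end{equation}

\begin{lem}
\label{lem:pair}
Let $c$ be a $k$-cochain on $\Omega$.
\begin{itemize}
\item[(a)] $\langle c\circ d_i\rangle=\langle c\rangle$ for $0\leq i\leq k+1$. So $\langle\delta c\rangle=\langle c\rangle$ if $k$ is odd.
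\item[(b)] If $k\geq1$ and $c^\circ(g;x_0,\dots,x_k)=c(g;x_1,\dots,x_k,gx_0)$, then $\langle c^\circ\rangle=\langle c\rangle$.
\item[(c)] If $k$ is odd and $c$ is alternating and periodic, then $\langle\delta c\rangle=0$.
\end{itemize}
\end{lem}

\begin{proof}
(a) By \eqref{eq:idem}, the sum of $z_{k+1}$ over $x_i$ equals $z_k\circ d_i$. For $i=0$ one uses the cyclicity of the trace and $e(x_0,x_1)=e(gx_0,gx_1)$. Now apply Lemma~\ref{lem:mtp} to $d_i$.

(b) For the same reasons $z_k^\circ=z_k$. Therefore the push-forward of $z_kc^\circ$ to the coordinate $x_1$ equals the push-forward of $z_kc$ to the coordinate $x_0$.

(c) A cycle of even length is an odd permutation, so $c^\circ=-c$. By (a) and (b), $\langle\delta c\rangle=\langle c\rangle=0$.
\end{proof}

\subsection{Connections}
A \emph{connection on $\Omega$} is an alternating $1$-cochain $b$ with
\[
b(g;x,gy)=b(g;x,y)+1.
\]

\begin{prop}
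\label{prop:pf}
Let $b$ be a connection on $\Omega$. For every $m\geq0$ there is an alternating periodic $2m$-cocycle $c_m$ on $\Omega$ such that
\[
r(P)|_\Omega=2^m\langle c_m\rangle .
\]
Moreover, $c_1=\delta b$. In particular, $r(P)|_\Omega=0$ if $\delta b=0$.
\end{prop}

\begin{proof}
We suppress $g$ from the notation. For $m\geq1$ let $p_m(x_0,\dots,x_{2m-1})$ be the Pfaffian of the matrix $(b(x_i,x_j))$, and put $c_m=\delta p_m$. Put $p_0=1$ and $c_0=1$. All these cochains are alternating. Expansion along the first row gives
\[
p_m(x_0,\dots,x_{2m-1})=\sum_{j=1}^{2m-1}(-1)^{j-1}b(x_0,x_j)\,p_{m-1}(x_1,\dots,\widehat{x_j},\dots,x_{2m-1}).
\]
Since $b(gx_0,x_j)=b(x_0,x_j)-1$, one obtains
\begin{equation}
\label{eq:pf}
p_m(gx_0,x_1,\dots,x_{2m-1})=p_m(x_0,\dots,x_{2m-1})-c_{m-1}(x_1,\dots,x_{2m-1}).
\end{equation}
Thus replacing $x_0$ by $gx_0$ changes $c_m(x_0,\dots,x_{2m})$ by $\delta c_{m-1}(x_1,\dots,x_{2m})=0$. So $c_m$ is periodic.

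By \eqref{eq:pf}, $p_m^\circ=-p_m+c_{m-1}\circ d_0$. Lemma~\ref{lem:pair} now yields $\langle c_m\rangle=\langle p_m\rangle=\frac12\langle c_{m-1}\rangle$, and the claim follows by induction.
\end{proof}

\section{Powers, contraction groups and the scale}
\label{s:dyn}

\subsection{Perturbing an element}
For $g\in G$ and a compact open subgroup $U$, put $U_\pm=\bigcap_{n\geq0}g^{\pm n}Ug^{\mp n}$. One calls $U$ \emph{tidy above} for $g$ if $U=U_-U_+$. The \emph{contraction group} of $g$ is
\[
\con(g)=\{x\in G\mid g^nxg^{-n}\to1\text{ as }n\to+\infty\}.
\]
We need the following facts about the scale function $s\colon G\to\Z_{\geq1}$.

\begin{fact}
\label{fact:willis}
Let $g\in G$.
\begin{itemize}
\item[(a)] Every compact open subgroup contains an open subgroup which is tidy above for $g$ (cf.~\cite{wil}).
\item[(b)] The function $s$ is locally constant and invariant under conjugation, and $g$ is uniscalar if, and only if, $s(g)=s(g^{-1})=1$ (cf.~\cite{wil}).
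\item[(c)] Conjugation by $g^{-1}$ multiplies the Haar measure of subsets of $\overline{\con(g)}$ by $s(g^{-1})$ (cf.~\cite[\S3]{bw}, and \cite{jaw} for non-metrisable groups).
\end{itemize}
\end{fact}

The next lemma is due to P.-E.~Caprace, C.~Reid and G.~Willis \cite{crw}. We include its short proof.

\begin{lem}
\label{lem:shadow}
Let $U$ be tidy above for $g$, and let $u\in U$. There is $t\in U$ such that $(gu)^nt\in Ug^n$ for all $n\geq0$. In particular, $\con(gu)=t\,\con(g)\,t^{-1}$, and $(gu)^n\in Ug^nU$ for all $n\in\Z$.
\end{lem}

\begin{proof}
Suppose that $t\in U$ satisfies the condition for all exponents $j\leq n$. Write $(gu)^nt=vg^n$ and $uv=w_-w_+$ with $w_\pm\in U_\pm$. Put $t'=t\,g^{-n}w_+^{-1}g^n\in U$. For $j\leq n$ one has $(gu)^jt'\in U(g^{j-n}w_+^{-1}g^{n-j})g^j=Ug^j$. Moreover, $(gu)^{n+1}t'=gw_-g^n\in Ug^{n+1}$. By induction and compactness, one $t$ works for all $n$.

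The statement on contraction groups follows because $U$ has a basis of open normal subgroups.
\end{proof}

\begin{cor}
\label{cor:proper}
The set $\Gnc$ is open and closed. For $g\in\Gnc$ and a compact set $C\subseteq G$, there are a neighbourhood $N$ of $g$ and $n_0$ such that $h^n\notin C$ for all $h\in N$ and $|n|>n_0$.
\end{cor}

\begin{proof}
Take $N=gU$ with $U$ as in Lemma~\ref{lem:shadow}. If $g$ is compact, the powers of every $h\in N$ stay in a compact set. Otherwise $\langle g\rangle$ is infinite and discrete, so $Ug^nU$ meets $C$ for only finitely many $n$.
\end{proof}

\subsection{Elements of non-trivial scale}
\begin{proof}[Proof of Theorem~C]
For $g\in G$ and $x,y\in Y$ put
\[
\lambda(g;x,y)=\log\frac{m_g\big(G_x\cap\overline{\con(g)}\big)}{m_g\big(G_y\cap\overline{\con(g)}\big)},
\]
where $m_g$ is a left Haar measure of $\overline{\con(g)}$. The function $\lambda$ is $G$-invariant and alternating, and $\delta\lambda=0$. It is locally constant in $g$: choose $U\subseteq G_x\cap G_y$ in Lemma~\ref{lem:shadow}, and note that conjugation by $t$ preserves $G_x$ and $G_y$. By Fact~\ref{fact:willis}(c),
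\[
\lambda(g;x,gy)=\lambda(g;x,y)+\log s(g^{-1}).
\]
So $\lambda(g;x,y)/\log s(g^{-1})$ is a connection with zero coboundary on the set $\{g\mid s(g^{-1})>1\}$. The same is true of $-\lambda(g^{-1};x,y)/\log s(g)$ on the set $\{g\mid s(g)>1\}$. By Proposition~\ref{prop:pf}, $r(P)$ restricts to zero on both sets. Their union is the complement of the set of uniscalar elements.
\end{proof}

\section{Cocycles on graphs of bounded degree}
\label{s:graph}

In this section we prove Theorem~E. Let $\Gamma$ be a connected graph of degree at most $D$, with vertex set $V$ and path metric $d$. A ball of radius $R$ has at most $(D+1)^R$ vertices. We fix $k\geq1$, to be chosen large in \S\ref{ss:resample}.

\subsection{Random Voronoi decompositions}
Let $\tau=(x_0,\dots,x_j)$ be a tuple of diameter at most $k$, and let $|\tau|$ be the set of probability vectors $t=(t_x)_{x\in V}$ supported on its entries. For $\xi\in[0,k]^V$, $t\in|\tau|$ and $p\in V$ put
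\[
F_p(t)=\sum_xt_x\,d(x,p),\qquad S_p(t)=F_p(t)-\xi_p,\qquad S_*(t)=\min_pS_p(t).
\]
One has
\begin{equation}
\label{eq:range}
-k\leq S_*(t)\leq k,\qquad S_p(t)\geq k+2\ \text{ for }p\notin B(x_0,3k+1).
\end{equation}
Let $0\leq\eta\leq1$. We call a $k$-walk $\sigma$ \emph{$\eta$-crowded} if, for some $t\in|\sigma|$, at least $k+1$ vertices $p$ satisfy $S_p(t)\leq S_*(t)+\eta$. By \eqref{eq:range}, this depends only on the restriction of $\xi$ to $B(x_0,3k+1)$.

Put $\beta=1+4\log(D+1)$. Let the $\xi_p$ be independent with density $\varphi(v)=\beta e^{-\beta v}/(1-e^{-\beta k})$ on $[0,k]$.

\begin{lem}
\label{lem:crowd}
The probability that a given $k$-walk is $0$-crowded is at most
\[
\pi_k=2k\,e^{k+2}\beta^{k+1}\,\frac{(k+1)^{(k+1)/2}}{k!}.
\]
\end{lem}

\begin{proof}
Let $\sigma=(x_0,\dots,x_k)$ be the walk, and put $B=B(x_0,3k+1)$. We parametrise $|\sigma|$ by the simplex $\Sigma=\{1\geq s_1\geq\dots\geq s_k\geq0\}$, giving $x_j$ the mass $s_j-s_{j+1}$, where $s_0=1$ and $s_{k+1}=0$. Then $\Sigma$ has volume $1/k!$, and
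\[
F_p(s)=d(x_0,p)+\sum_{j=1}^ks_j\big(d(x_j,p)-d(x_{j-1},p)\big).
\]
Let $T\subseteq B$ have $k+1$ elements, and consider the affine map
\[
L_T\colon\R^{k+1}\to\R^T,\qquad L_T(s,u)=(F_p(s)-u)_{p\in T}.
\]
As $\sigma$ is a walk, the matrix of $L_T$ has entries in $\{0,\pm1\}$. By Hadamard's inequality, $|\det L_T|\leq(k+1)^{(k+1)/2}$.

If all $p\in T$ attain the minimum $S_*$ at a common point, then $(\xi_p)_{p\in T}$ lies in the image under $L_T$ of
\[
\big\{(s,u)\in\Sigma\times[-k,k]\ \big|\ \xi_q\leq F_q(s)-u\text{ for all }q\in B\setminus T\big\}.
\]
We condition on the $\xi_q$ with $q\notin T$, change variables, and then average over these $\xi_q$. This bounds the probability that $\sigma$ is $0$-crowded by
\begin{equation}
\label{eq:ties}
(k+1)^{(k+1)/2}\int_{\Sigma\times[-k,k]}\ \sum_T\ \prod_{p\in T}\varphi(F_p-u)\prod_{q\in B\setminus T}(1-a_q)\ \dd s\,\dd u,
\end{equation}
where $a_q=\PP(\xi_q>F_q(s)-u)$.

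Put $\kappa=1/(e^{\beta k}-1)$ and $\Lambda=\sum_{q\in B}a_q$. The form of the density gives $\varphi(F_p-u)\leq\beta(a_p+\kappa)$, and $\kappa|B|\leq\kappa(D+1)^{4k}\leq1$. Also $\prod_{q\in B\setminus T}(1-a_q)\leq e^{k+1-\Lambda}$. Hence the integrand in \eqref{eq:ties} is at most
\[
\frac{\beta^{k+1}(\Lambda+1)^{k+1}}{(k+1)!}\,e^{k+1-\Lambda}\leq\beta^{k+1}e^{k+2}.
\]
The domain of integration has volume $2k/k!$, and this proves the claim.
\end{proof}

\subsection{Resampling}
\label{ss:resample}
By Stirling's formula, $\pi_k^{1/k}\to0$ as $k\to\infty$. So there is $k_0=k_0(D)$ such that
\begin{equation}
\label{eq:k0}
2e\,(D+1)^{9k}\,\pi_k\leq1\qquad\text{for all }k\geq k_0.
\end{equation}
From now on $k\geq k_0$.

By compactness of $|\sigma|$, the events ``$\sigma$ is $\eta$-crowded'' decrease to the event ``$\sigma$ is $0$-crowded'' as $\eta\to0$. Their probabilities depend only on the matrix $(d(x_i,p))_{i\leq k,\,p\in B}$, for which there are finitely many possibilities. We may therefore fix $\eta=\eta(D,k)\in(0,1]$ such that every $k$-walk in every $\Gamma$ is $\eta$-crowded with probability at most $2\pi_k$.

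For $x\in V$ let $A_x$ be the event that some $k$-walk starting at $x$ is $\eta$-crowded. It is determined by the variables in $B(x,3k+1)$. It can share variables with $A_y$ only if $d(x,y)\leq6k+2$, hence for at most $\Delta=(D+1)^{8k}$ vertices $y$, including $x$. By \eqref{eq:k0},
\[
\PP(A_x)\leq2(D+1)^k\pi_k\leq1/(e\Delta).
\]
We use the following case of the theorem of R.~Moser and G.~Tardos \cite[Theorem~1.2]{mt}, in which all weights equal $1/\Delta$.

\begin{fact}
\label{fact:mt}
Consider finitely many events, each determined by a subset of a finite family of independent random variables. Assume that each event has probability at most $1/(e\Delta)$ and shares variables with at most $\Delta-1$ others, where $\Delta\geq2$. Repeatedly choose an event which currently occurs, by any rule, and resample its variables. Then the expected number of times a given event is resampled is at most $1/(\Delta-1)$.
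\end{fact}

\begin{lem}
\label{lem:field}
For every $n\geq1$ and every $\Gamma$ there is a random element $\xi$ of $[0,k]^V$ such that
\begin{itemize}
\item[(a)] $\PP(\xi\in A_x)\leq2/n$ for all $x\in V$;
\item[(b)] the law of $\xi$ on $B(x,3k+1)$ depends only on the graph $B(x,R)$, compatibly with isomorphisms, where $R$ depends only on $k$ and $n$.
\end{itemize}
\end{lem}

\begin{proof}
Let $\xi^0$ have independent coordinates with density $\varphi$. Given $\xi^j$, assign fresh independent priorities, uniform in $[0,1]$, to all vertices. Call $x$ \emph{selected in round $j$} if $\xi^j\in A_x$ and $x$ has the highest priority in $B(x,6k+2)$. The balls $B(x,3k+1)$ around the selected vertices are disjoint. Resampling the variables in these balls gives $\xi^{j+1}$. Note that
\[
\PP(x\text{ is selected in round }j)\geq\PP(\xi^j\in A_x)/\Delta .
\]
Fix $x$. If only the vertices in $B(x,n(6k+2))$ may be selected, the first $n$ rounds are unchanged on $B(x,3k+1)$. The restricted process is an initial part of a run of the algorithm in Fact~\ref{fact:mt}, since the events selected in one round can be resampled one after the other. Hence
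\[
\sum_{j=0}^{n-1}\PP(\xi^j\in A_x)\leq\frac{\Delta}{\Delta-1}\leq2.
\]
Put $\xi=\xi^J$, where $J$ is independent and uniform in $\{0,\dots,n-1\}$. Then (a) holds. Property (b) holds because each round has bounded range and uses only the graph structure.
\end{proof}

\subsection{The homotopy}
\begin{proof}[Proof of Theorem~E]
Fix a smooth function $\theta\colon\R\to[0,1]$ which is $0$ on $(-\infty,-1]$ and $1$ on $[0,\infty)$. For $\xi\in[0,k]^V$ and a probability vector $t$ whose support has diameter at most $k$, put
\[
w_p(t)=\prod_{q\in V}\theta\Big(\frac{S_q(t)-S_p(t)}{\eta}\Big),\qquad\Phi_\xi(t)_p=\frac{w_p(t)}{\sum_qw_q(t)}.
\]
A vertex attaining $S_*(t)$ has $w_p(t)=1$, and $w_p(t)>0$ implies $S_p(t)<S_*(t)+\eta$. By \eqref{eq:range}, on $|\tau|$ only the vertices $p,q\in B(x_0,3k+1)$ matter. So $\Phi_\xi$ is a smooth map from $|\tau|$ to the probability vectors on this ball. Its first derivatives are bounded in terms of $D$ and $k$ alone.

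To a $k$-cochain $c$ we attach the differential form
\[
W_c=\sum_{p_0,\dots,p_k}c(p_0,\dots,p_k)\,u_{p_0}\,\dd u_{p_1}\wedge\dots\wedge\dd u_{p_k}
\]
on the probability vectors $u$ with support in a given finite set. If $c$ is alternating, then $\int_\sigma W_c=c(\sigma)$, where a tuple is regarded as an affine singular simplex. If $c$ is a cocycle, then $W_c$ is closed. To see this, fix $q$ and substitute $c(p_0,\dots,p_k)=\sum_i(-1)^ic(q,p_0,\dots,\widehat{p_i},\dots,p_k)$ in $\dd W_c$. Each term vanishes because $\sum_p\dd u_p=0$.

Let $H_\xi(\lambda,t)=(1-\lambda)t+\lambda\Phi_\xi(t)$. For $\tau\in V^k$ of diameter at most $k$ put
\[
(h_\xi c)(\tau)=-\int_{[0,1]\times\tau}H_\xi^*W_c,
\]
and put $(h_\xi c)(\tau)=0$ for all other $\tau$. This is alternating in $\tau$. It is a linear combination of values of $c$ on $B(x_0,3k+1)$ with coefficients bounded in terms of $D$ and $k$. For an alternating cocycle $c$ and a $k$-walk $\sigma$, Stokes' theorem on $[0,1]\times\sigma$ gives
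\begin{equation}
\label{eq:stokes}
(c-\delta h_\xi c)(\sigma)=\int_\sigma\Phi_\xi^*W_c .
\end{equation}
The right-hand side is at most $M\max|c|$ in absolute value, where $M=M(D,k)$ and the maximum is taken over $B(x_0,3k+1)^{k+1}$.

If $\xi\notin A_{x_0}$, the right-hand side of \eqref{eq:stokes} is zero. Indeed, at every point of $\sigma$ at most $k$ coordinates of $\Phi_\xi$ are non-zero. At an interior point, a coordinate which vanishes has a minimum there, so its differential vanishes too. Every non-zero term of $W_c$ involves $k+1$ distinct coordinates, and hence pulls back to zero.

For $\eps>0$ choose $n\geq2M/\eps$, and let $h_\Gamma$ be the expectation of $h_\xi$ for the random element of Lemma~\ref{lem:field}. Then (a), (b) and (c) hold. For $\eps=0$, take the limit of the bounded coefficients $a_\Gamma(\tau,\sigma)$ along a fixed non-principal ultrafilter on the integers $n$. Properties (a) and (b) pass to the limit.
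\end{proof}

\section{The rank on non-compact elements}
\label{s:proofs}

We return to the notation of Section~\ref{s:rank}. The stabiliser $G_0$ of the component of $o$ in $Y$ is an open subgroup. The kernel $e$ restricts to an idempotent kernel on $G_0/\caO$, and the measure in \eqref{eq:rank} is supported in $G_0$. So it suffices to prove Theorems~A and~B for $G_0$. We therefore assume in \S\S\ref{ss:quot}--\ref{ss:finrank} that $Y$ is connected.

\subsection{The quotient graphs}
\label{ss:quot}
For $g\in\Gnc$ the group $\langle g\rangle\cong\Z$ acts freely and properly on $Y$. Let $Y_g=\langle g\rangle\backslash Y$, with loops and repeated edges removed. It is a connected graph of degree at most $D$. A periodic cochain $c$ on $\Gnc$ defines a cochain $c_g$ on each $Y_g$.

By Corollary~\ref{cor:proper}, for $x,y\in Y$ and $R\geq0$ the function
\[
\Z\to\Z,\qquad n\mapsto\min\{d(g^nx,y),R\},
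\]
depends in a locally constant way on $g\in\Gnc$. This has two consequences. First, the ball of radius $R$ around the image of $x$ in $Y_g$, viewed as a quotient of $B(x,R)$, is locally constant in $g$. Secondly, $\Gnc$ carries a connection: let $b(g;x,y)$ be the mean of the finitely many integers $n$ which minimise $d(g^nx,y)$. Let $c_m$ be the cocycles attached to $b$ by Proposition~\ref{prop:pf}.

\subsection{Arbitrary t.d.l.c.~groups}
\begin{proof}[Proof of Theorem~A]
Fix an even number $k=2m\geq k_0(D)$, and put $c=c_m$. The set
\[
C=\{g\in\Gnc\mid d(o,go)\leq k+1\}
\]
is compact. For $\eps>0$ apply Theorem~E to the graphs $Y_g$, and define
\[
h(g;x_0,\dots,x_{k-1})=(h_{Y_g}c_g)(\bar x_0,\dots,\bar x_{k-1}),
\]
where $\bar x$ is the image of $x$ in $Y_g$. This function is alternating and periodic. It is $G$-invariant by Theorem~E(a), and locally constant in $g$ by Theorem~E(c) and \S\ref{ss:quot}. By Proposition~\ref{prop:pf} and Lemma~\ref{lem:pair}(c),
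\[
r(P)|_{\Gnc}=2^m\langle c-\delta h\rangle .
\]
Consider the representative \eqref{eq:rep} of $\langle c-\delta h\rangle$. It is supported in $C$, and only the $k$-walks starting at $o$ contribute to it. The functions $c$ and $z_k$ are bounded on $C\times B(o,3k+1)^{k+1}$. By Theorem~E(b), the density of the representative is therefore bounded by $\eps$ times a constant independent of $\eps$. This proves the first claim. The second follows by letting $\eps\to0$.
\end{proof}

\subsection{Groups which are locally of finite rank}
\label{ss:finrank}
To obtain an exact identity we embed the graphs $Y_g$ in one graph of bounded degree which does not depend on $g$. Theorem~E can then be applied with $\eps=0$.

Assume that $G$ has a compact open subgroup of finite rank. Then all compact open subgroups have finite rank. Let $\Omega$ be the open and closed set of non-compact uniscalar elements. For $g\in\Omega$ and $x\in Y$, let $\ell_g(x)$ be the sequence $(g^nx)_{n\in\Z}$, taken up to a shift of the index. We call it a \emph{line}. Let $\caL$ be the $G$-graph whose vertices are all lines, and in which distinct lines $\ell_g(x)$ and $\ell_g(y)$ are joined whenever $g\in\Omega$ and $x,y$ are adjacent. Then $\ell_g$ identifies $Y_g$ with a connected subgraph of $\caL$.

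\begin{lem}
\label{lem:lines}
\begin{itemize}
\item[(a)] For every line $\ell$, the set of $g\in\Omega$ with $\ell\in\ell_g(Y)$ is a coset of a compact open subgroup. In particular, $g\mapsto\ell_g(x)$ is locally constant for every $x\in Y$.
\item[(b)] The graph $\caL$ has bounded degree.
\end{itemize}
\end{lem}

\begin{proof}
Let $\ell=(x_n)$ with $x_n=g_0^nx_0$ and $g_0\in\Omega$. Put $U=\bigcap_nG_{x_n}$.

(a) The element $g_0$ normalises a compact open subgroup. That subgroup is topologically finitely generated, so it has a basis of open subgroups which are invariant under all continuous automorphisms. One of them lies in $G_{x_0}$, and hence in $U$. So $U$ is open. The elements $g$ with $gx_n=x_{n+1}$ for all $n$ form the coset $g_0U$. They normalise $U$ and are non-compact, so they belong to $\Omega$.

(b) Let $d$ be the rank of $\caO$. Then $U$ is topologically generated by $d$ elements, so it has at most $(D!)^d$ continuous homomorphisms to $\mathrm{Sym}(D)$. The intersection $U'$ of their kernels has index at most $(D!)^{(D!)^d}$. It is normalised by every $g\in g_0U$, and it fixes every neighbour of $x_0$.

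Each neighbour of $\ell$ has the form $\ell_g(y)$ with $g\in g_0U$ and $y$ adjacent to $x_0$. For $u\in U'$ one has $(gu)^n\in g^nU'$, and hence $(gu)^ny=g^ny$. So $\ell_g(y)$ depends only on $y$ and $gU'$. Thus $\ell$ has at most $D\cdot(D!)^{(D!)^d}$ neighbours.
\end{proof}

\begin{proof}[Proof of Theorem~B]
By Theorem~C it suffices to show that $r(P)|_\Omega=0$. Let $D'\geq1$ bound the degree of $\caL$. Fix an even number $k=2m\geq k_0(D')$, and let $c$ be the restriction of $c_m$ to $\Omega$.

For $g\in\Omega$ let $\caL_g$ be the component of $\caL$ containing $Y_g$. For a vertex $\ell$ of $\caL_g$, let $\kappa_g(\ell)$ be the uniform distribution on the vertices of $Y_g$ nearest to $\ell$ in $\caL$. By Lemma~\ref{lem:lines}, there are finitely many such vertices, and $\caL_g$ and $\kappa_g(\ell)$ are locally constant in $g$. Extend $c_g$ multilinearly to probability vectors, and put
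\[
c'_g(\ell_0,\dots,\ell_k)=c_g\big(\kappa_g(\ell_0),\dots,\kappa_g(\ell_k)\big).
\]
This is an alternating cocycle on $\caL_g$ which extends $c_g$. Each of its values is locally constant in $g$.

Apply Theorem~E with $\eps=0$ to the components of $\caL$, and define
\[
h(g;x_0,\dots,x_{k-1})=(h_{\caL_g}c'_g)\big(\ell_g(x_0),\dots,\ell_g(x_{k-1})\big).
\]
This is a finite sum whose coefficients depend only on $\caL$ and on the lines $\ell_g(x_i)$. So $h$ is locally constant in $g$. It is also $G$-invariant, alternating and periodic. By Theorem~E(b), $c=\delta h$ on all $k$-walks, and therefore on the support of $z_k$. Proposition~\ref{prop:pf} and Lemma~\ref{lem:pair}(c) give $r(P)|_\Omega=2^m\langle\delta h\rangle=0$.
\end{proof}

\subsection{Induced modules and admissible modules}
\begin{proof}[Proof of Corollary~D]
(a) By Theorem~B or Theorem~C, $r(P)$ has a representative supported on compact elements. Every compact element lies in a compact open subgroup. So $r(P)$ is a finite sum of classes $[f\mu_K]$, where $K$ is a compact open subgroup and $f$ is supported in $K$. After averaging over conjugation by $K$, the function $f$ is a locally constant class function on $K$. Hence it is a linear combination of conjugates $\overline{\chi_E}$ of characters of irreducible discrete $K$-modules $E$. It remains to note that $[\overline{\chi_E}\,\mu_K]=r(\idn_K^G E)$.

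(b) For admissible $V$, the dimension of $\Hom_G(P,V)$ is the trace of $r(P)$ on $V$. By (a) and Frobenius reciprocity, it is a linear combination of numbers $\dim\Hom_K(E,V)$, with coefficients independent of $V$. For the last claim, apply this to the terms of a finite projective resolution of the trivial module.
\end{proof}

\end{document}
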